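\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\T}{\mathbb T^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Ergodicity of $C^1$ Anosov diffeomorphisms]{A non-ergodic area-preserving $C^1$ Anosov diffeomorphism and the critical regularity for ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an area-preserving $C^1$ Anosov diffeomorphism of the two-torus which is not ergodic. For any $\beta<1/2$, its derivative can be given the modulus of continuity $|\log r|^{-\beta}$. The exponent $1/2$ is sharp: ergodicity holds whenever the modulus of continuity $\omega$ of the derivative satisfies $\int_0^1\omega(r)^2\,dr/r<\infty$.
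\end{abstract}

\maketitle

\section{Introduction}

A $C^1$ diffeomorphism $f$ of a closed Riemannian manifold $M$ is \emph{Anosov} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^u$ and constants $C,c>0$ such that
$$\|Df^n|_{E^s}\|\le Ce^{-cn},\qquad \|Df^{-n}|_{E^u}\|\le Ce^{-cn}\qquad(n\ge0).$$
We take $M=\T=\mathbb R^2/\mathbb Z^2$ and suppose that $f$ preserves the area $m$. Then $f$ is \emph{ergodic} if every invariant Borel set has area $0$ or $1$. The basic example is the automorphism $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. We measure regularity by
$$\omega_f(r)=\sup\{\|Df(z)-Df(z')\|:d(z,z')\le r\},$$
and consider the following condition.

\begin{assumption}\label{sqdini}
$\displaystyle\int_0^1\omega_f(r)^2\,\frac{dr}r<\infty$.
\end{assumption}

Our main result is the following.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] Let $0<\beta<1/2$. Every $C^1$-neighborhood of $A$ contains an area-preserving Anosov diffeomorphism $f$ which is not ergodic and satisfies $\omega_f(r)=O(|\log r|^{-\beta})$ as $r\to0$.
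\item[(ii)] Every area-preserving $C^1$ Anosov diffeomorphism of $\T$ satisfying Assumption \ref{sqdini} is ergodic. This applies in particular if $\omega_f(r)=O(|\log r|^{-\beta})$ with $\beta>1/2$.
\end{itemize}
\end{theorem}

Products with hyperbolic automorphisms give non-ergodic volume-preserving $C^1$ Anosov diffeomorphisms of $\mathbb T^d$ for all $d\ge4$. We do not settle the endpoint $\beta=1/2$.

The starting point of this paper is the work of Wang, Zou and Cao \cite{WZC}. Extending Gelfert \cite{Ge}, they showed that Katok's approximation of hyperbolic measures by horseshoes \cite{Ka}, with control of the exponents, holds for $C^1$ diffeomorphisms whose Oseledec splitting is dominated. This belongs to a program of replacing the $C^{1+\alpha}$ hypothesis of Pesin theory by domination. It has been carried out for stable manifolds by Abdenur, Bonatti and Crovisier \cite{ABC}, for the entropy formula by Sun and Tian \cite{ST}, and for the Ledrappier--Young formula by Tong \cite{To}. Without domination, stable manifolds need not exist \cite{BCS}. The program has not reached ergodicity. Anosov \cite{An} proved that volume-preserving $C^2$ Anosov diffeomorphisms are ergodic, and to our knowledge the $C^1$ case has been open since then. Part (i) shows that here even uniform hyperbolicity cannot replace regularity.

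Several earlier examples point in this direction. Bowen \cite{Bo} constructed a $C^1$ horseshoe of positive measure, and Robinson and Young \cite{RY} a $C^1$ Anosov diffeomorphism whose foliations are not absolutely continuous. Neither construction is conservative. Quas \cite{Qu}, building on Bramson and Kalikow \cite{BK}, found a non-ergodic $C^1$ expanding circle map preserving Lebesgue measure. Its natural area-preserving extension involves the derivative of the circle map, and so is not $C^1$. In the other direction, ergodicity is $C^1$-generic among conservative Anosov diffeomorphisms; see \cite{ACW} for a much more general theorem. The classical distortion estimates require the Dini condition $\int_0^1\omega_f(r)\,dr/r<\infty$, which corresponds to $\beta>1$; see \cite{DGT} for recent work in that class. Part (ii) goes beyond this condition. Square summability is known to be critical for the uniqueness of $g$-measures \cite{JO,BHS} and for the absolute continuity of quasisymmetric maps \cite{Ca}. These results suggested the threshold, but we do not use them.

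Section 2 collects notation and tools. Parts (i) and (ii) are proved in Sections 3 and 4, which are independent of each other.

\section{Preliminaries}

Fix $0<\beta<1/2$ and put
$$\eps=\tfrac1{20}(\tfrac12-\beta),\qquad N_n=\lceil2^{4\eps n}\rceil .$$
In Sections 2 and 3, $C$ and $c$ are positive constants that depend only on $\beta$, unless we say otherwise.

\subsection{Strips}
We use orthonormal coordinates $(x,y)$ in which $A=\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda=(3+\sqrt5)/2$. We call $y$ the \emph{height}. Fix a Markov partition of $A$ into small open rectangles $R_i$, $i\in\mathcal A$, with sides parallel to the axes. Thus $R_i\cap A^{-1}R_j$ is either empty or a subrectangle of full height in $R_i$, whose image has full width in $R_j$. Let $\delta_*$ be a small absolute constant.

\begin{definition}
Let $g_0,g_1,\dots$ be smooth area-preserving diffeomorphisms, and put $f_t=A\circ g_0\circ\dots\circ g_t$. The \emph{strips of generation $t$} are the nonempty sets defined inductively by
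$$S_i=R_i,\qquad S_{i_0\dots i_t}=R_{i_0}\cap f_{t-1}^{-1}S_{i_1\dots i_t}.$$
The sequence is \emph{adapted} if, for each $t$, $\|Df_t-A\|\le\delta_*$ and $g_t$ is the time-one map of a vector field compactly supported in the union of the strips of generation $t$.
\end{definition}

Let the sequence be adapted. By induction, the strips of generation $t+1$ refine those of generation $t$, and $g_s$ preserves each strip of generation at most $s$. Hence $f_{t-1}$ may be replaced in the definition by any $f_s$ with $s\ge t$, or by the limit $f=\lim f_s$ when it exists in $C^1$. The strips are then the cylinders of $f$.

By invariance of cones, each strip has the form $\{x^-(y)<x<x^+(y)\}$ and has full height in its rectangle, with $\dot x^\pm=O(\delta_*)$. On the strips of generation $t$ define the \emph{width} and the \emph{relative position}
$$\rho_t=x^+-x^-,\qquad u_t=\frac{x-x^-}{\rho_t}-\frac12 .$$
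Considering the image of a horizontal section of a strip, we get $\rho_{t-1}(f_{t-1}z)=(\lambda+O(\delta_*))\rho_t(z)$. Since $\log\lambda=0.96\ldots$,
\begin{equation}\label{width}
e^{-t}\le\rho_t\le e^{-0.9t}\qquad\text{for large }t.
\end{equation}

The midpoints of the horizontal sections form the \emph{center line} of a strip. We give the center lines of generation $t$ the measure $d\mu_t=\rho_t\,dy$. For $p$ on the center line of $S_{i_0\dots i_t}$, let $\pi p$ be the point of the center line of $S_{i_1\dots i_t}$ at the height of $f_{t-1}p$. The map $\pi$ contracts heights by a factor less than $1/2$.

\subsection{Markers}
We need a version of Krieger's marker lemma \cite{Kr} in which the markers are nested and are determined by a short part of the past. The coloring in the proof is due to Linial \cite{Li}.

\begin{lemma}\label{markers}
There are $n_1$ and shift-equivariant rules assigning to each sequence in $\mathcal A^{\mathbb Z}$ sets $M_n\subset\mathbb Z$, $n\ge n_1$, with the following properties.
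\begin{itemize}
\item[(1)] $M_{n+1}\subset M_n$, and distinct elements of $M_n$ differ by more than $N_n$.
\item[(2)] Whether $j\in M_n$ depends only on the letters in positions $[j-CN_n^4,j]$.
\item[(3)] Suppose an invariant probability gives each word of length $\ell$ mass $O(2^{-\ell})$. Then $M_n$ misses a given interval of length $CN_n$ with probability $O((3/4)^{N_n})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=\#\mathcal A$. Fix a large integer $J$, and then a large $n_1$. Put $M_{n_1-1}=\mathbb Z$. We construct $M_n$ from $M_{n-1}$, writing $N=N_n$.

There are $\bar r=\lceil CN^3\rceil$ sets $\mathcal S_1,\dots,\mathcal S_{\bar r}$ of words of length $JN$ such that, given one word and $6N$ words different from it, some $\mathcal S_r$ contains the first and none of the others. Indeed, put each word in each set independently with probability $1/(6N+1)$. A given set serves a given tuple with probability at least $c/N$, and there are at most $e^{CN^2}$ tuples.

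Let $w_j$ be the word of length $JN$ ending at position $j$. The \emph{color} of $j$ is the least $r$ such that $w_j\in\mathcal S_r$ and $w_i\notin\mathcal S_r$ for $0<|i-j|\le3N$. If $j$ has no color, then $w_j$ has a period at most $3N$. Colored positions within distance $3N$ have different colors. Call $j+6N$ a \emph{restart} if $j$ is colored and has the least color among the positions within $3N$ of it. Restarts depend only on the past and are more than $3N$ apart. By following decreasing colors, we find a restart within $9N\bar r$ of each colored position.

From each restart, scan to the right for $\ell_n=9JN\bar r$ positions, stopping earlier just before the next restart if there is one. During a scan, select the first element of $M_{n-1}$, and then each element of $M_{n-1}$ lying more than $N$ after the previous selection. Finally, discard every selected position that has another selected position at most $N$ before it. What remains is $M_n$. Properties (1) and (2) hold. If $j'$ is discarded because of $j''$, then $j''$ is kept, since otherwise two restarts would lie within distance $2N$. Hence $M_n$ meets $[j-2N,j]$ for each scanned $j\in M_{n-1}$.

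Choose $C_0$ with $2\sum_{k\le n}N_k\le C_0N_n$ for all $n$. If $M_n$ misses $[j-C_0N_n,j]$, then for some $k\le n$ a position in $[j-C_0N_k,j]$ is not scanned at step $k$. There is no restart among the $\ell_k$ positions ending there. So, apart from at most $3\ell_k/J$ letters at its ends, the word of length $\ell_k$ ending at $j$ consists of blocks of length $JN_k$ with periods at most $3N_k$. Call such words \emph{dull}. There are at most $(2q)^{6\ell_k/J}\le1.1^{\ell_k}$ dull words of length $\ell_k$. As $n_1$ is large, at most $1.5^\ell$ words of length $\ell$ are concatenations of dull words.

If $M_n$ misses $[-C_0N_n,N_n]$, then every $j\in[0,N_n]$ ends a dull word. Hence some word of length $\ell>N_n$ ending at $N_n$ is a concatenation of dull words. Summing $1.5^\ell2^{-\ell}$ over $\ell>N_n$ gives (3).
\end{proof}

\subsection{The intrinsic square function}
For a bounded function $\psi$ on $\T$, let
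$$\osc_\psi(z,r)=\sup_\Psi\Big|\int\psi\Psi\,dm\Big|,$$
where $\Psi$ is supported in $B(z,r)$, has integral zero and is $r^{-3}$-Lipschitz. Note that $\osc_\psi(z,r)\le8\osc_\psi(z,r')$ for $r\le r'\le2r$. We use the following theorem of Wilson, transferred from $\mathbb R^2$ to $\T$ by lifting and truncating.

\begin{theorem}[\cite{Wi}]\label{wilson}
For $1<q<\infty$,
$$\Big\|\Big(\int_0^{1/4}\osc_\psi(\cdot,r)^2\frac{dr}r\Big)^{1/2}\Big\|_q\le C_q\|\psi\|_q .$$
\end{theorem}

\subsection{A constancy lemma}
The next lemma is a form of Allard's strong constancy lemma \cite{Al}.

\begin{lemma}\label{const}
Let $E\subset\T$ be measurable. Suppose that
$$\Big|\int_E\nabla\psi\,dm\Big|\le\eta(r)r^2\|\nabla\psi\|_\infty$$
for all $C^1$ functions $\psi$ supported in a disk of radius $r$, where $\eta(r)\to0$ as $r\to0$. Then $m(E)\in\{0,1\}$.
\end{lemma}

\begin{proof}
Otherwise, by the density theorem and connectedness, there are $r_k\to0$ and $z_k$ such that $E$ has density $1/2$ in $B(z_k,r_k/2)$. Rescale $B(z_k,r_k)$ to the unit disk, and let $\phi_k$ be the rescaled indicator of $E$. By the Hahn--Banach theorem, $\nabla\phi_k=\dv F_k$ for matrix-valued measures $F_k$ whose masses tend to zero. After a mollification that changes $\phi_k$ by $o(1)$ in $L^1$, we may assume both are smooth on $B(0,0.9)$. Let $\zeta$ be a smooth function supported in that disk and equal to $1$ on $B(0,1/2)$. Then
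$$\zeta\phi_k=\Delta^{-1}\dv\dv(\zeta F_k)+\Delta^{-1}\dv(\phi_k\nabla\zeta-F_k\nabla\zeta).$$
The first term tends to zero in measure, by the weak $(1,1)$ inequality for singular integrals. The second is the convolution of the locally integrable kernel $cz/|z|^2$ with an $L^1$-bounded sequence, so it is precompact in $L^1_{\rm loc}$. Thus a subsequence of $\phi_k$ converges in $L^1(B(0,1/2))$. The limit is an indicator function with mean $1/2$ and zero gradient, which is impossible.
\end{proof}

\section{The proof of Theorem \ref{main} (i)}

First we associate to each measurable $\phi:\T\to[0,1]$ a diffeomorphism $f[\phi]$ close to $A$. In a sparse family of strips, the perturbation moves the points where $\phi$ is locally large to the right, and those where it is locally small to the left. Next, Schauder's theorem gives a function $\phi$, far from constant, which is almost invariant under $f[\phi]$ itself. If $\phi$ oscillated much at small scales, the perturbation would make it correlate with too many of the nearly orthogonal functions $u_t$. This gives compactness in $L^2$, and a limit is a nonconstant invariant function.

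\subsection{The construction of $f[\phi]$}
For $t\ge1$ let $n(t)=\lfloor\log_2t\rfloor$ be the \emph{level} of $t$. Put
$$\gamma_t=t^{-1/2+3\eps},\qquad\delta_n=2^{-\beta n},\qquad B_n=N_n/n^2 .$$
Let $t_0=2^{n_0}$ be large. The constants $C,c$ do not depend on $n_0$ or $\phi$.

For $t\ge t_0/4$, call the strip $S_{i_0\dots i_t}$ \emph{marked} if $t\in M_{n(t)}$. This is determined by the word $i_0\dots i_t$, because $16\eps<1/2$. Let $\Omega_t$ be the union of the marked strips of generation $t$. By Lemma \ref{markers},
\begin{equation}\label{sparse}
f_{t-1}\Omega_t\subset\Omega_{t-1},\qquad\Omega_s\cap\Omega_t=\emptyset\quad\text{if }0<t-s\le N_{n(s)}.
\end{equation}

We take $g_t=\mathrm{id}$ for $t<t_0$. For $t\ge t_0$ and $n=n(t)$, we construct inductively a map $g_t$ supported in $\Omega_t$ and a function $\alpha_t\ge0$ on the marked center lines, with the following properties.
\begin{itemize}
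\item[(H1)] $\alpha_t+\rho_t|d\alpha_t/dy|\le C\gamma_t$. If $z$ lies in the strip of $p$ and their heights differ by at most $10\rho_t(p)$, then
$$\rho_t(p)^{-1}|g_tz-z|+\|Dg_t(z)-I\|+\rho_t(p)\|D^2g_t(z)\|\le C\alpha_t(p).$$
\item[(H2)] $\sum_{0\le i\le t-2^n}\alpha_{t-i}(\pi^ip)\le B_n$.
\item[(H3)] $Z_t:=D(g_{2^n}\circ\dots\circ g_t)-I$ satisfies $\|Z_t\|\le\delta_n$.
\end{itemize}
By (H3), $\|Df_t-A\|\le C\delta_{n_0}$. So the sequence is adapted, and every composition $g_s\circ\dots\circ g_t=f_{s-1}^{-1}\circ f_t$ is $C^1$-close to the identity.

In the next two lemmas we assume that (H1)--(H3), and the lemmas themselves, hold for generations less than $t$.

\begin{lemma}\label{sep}
If $z\in\Omega_s$ and $t\ge s+N_{n(s)}$, then $\rho_t(z)\le Ce^{-(t-s)/2}\rho_s(z)$.
\end{lemma}

\begin{proof}
By the induction hypothesis, the widths of the marked strips of generation less than $t$ through any point $z$ decrease geometrically. Downward induction on $j$, using (H1), then gives for $j\le j'<t$
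\begin{equation}\label{disp}
|g_j\circ\dots\circ g_{j'}(z)-z|\le C\gamma_{t_0}\sum_{j\le k\le j',\ z\in\Omega_k}\rho_k(z)\le\frac{\rho_j(z)}{100}.
\end{equation}

The map $F=f_0\circ f_1\circ\dots\circ f_{t-1}$ sends the horizontal section of generation $t$ through $z$ to a curve of bounded length. So it suffices to prove $|DF(z_0)\partial_x|\ge ce^{(t-s)/2}/\rho_s(z)$ for each $z_0$ in this section. Put $z_{i+1}=f_{t-1-i}z_i$, and let $\xi_i$ be the image of $\partial_x$ at $z_i$. For $i<s$, the point $z_i$ lies in a strip of generation $s-i$ which is marked or is an exact rectangle. Moreover
$$f_{t-1-i}=f_{s-1-i}\circ g_{s-i}\circ\dots\circ g_{t-1-i}.$$
For $s\le j<t$, let $a_{ij}$ be the value of $\|Dg_{j-i}-I\|$ at the point where $g_{j-i}$ is applied in this composition. By Lemma \ref{flat} and (F1) below, used for earlier generations,
$$du_{s-i-1}(\xi_{i+1})\ge du_{s-i}(\xi_i)\exp\Big(-C(s-i)^{-20}-C\sum_ja_{ij}\Big).$$
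Each of the last $t-s$ steps expands $\xi_i$ by at least $2$. Hence
$$|\xi_t|\ge c\,2^{t-s}\rho_s(z)^{-1}\exp\Big(-C\sum_{i,j}a_{ij}\Big).$$

Fix $j$ and a level $n\ge n_0$, and consider the indices $i$ with $n(j-i)=n$. These $a_{ij}$ vanish unless $j\in M_n$ for the itinerary of $z$. Suppose $j\in M_n$. The maps $f_k$ contract the vertical direction, so by \eqref{disp} the points where the maps $g_{j-i}$ are applied stay within height $\rho_{j-i}$ of a single $\pi$-orbit. By (H1) and (H2), these $a_{ij}$ sum to at most $CB_n$. Since $N_{n(t)}\le C(t-s)$,
$$\sum_{i,j}a_{ij}\le C\sum_{n=n_0}^{n(t)}\Big(1+\frac{t-s}{N_n}\Big)B_n\le\frac C{n_0}(t-s).$$
The lemma follows for large $n_0$.
\end{proof}

Let $e_t(z)$ be the image at $z$ of the horizontal direction under $f_{t-1}^{\,n(t)^2}$. It approximates the unstable direction of $f_{t-1}$.

\begin{lemma}\label{flat}
On $\Omega_t$, the quantities
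$$\rho_t\|D^2(g_j\circ\dots\circ g_{j'})\|\ \ (j\le j'<t),\qquad\rho_t|\ddot x^\pm|,\qquad|\dot x^+-\dot x^-|,\qquad\rho_t|\nabla e_t|,$$
and the angle between $Df_{t-1}e_t$ and $e_{t-1}\circ f_{t-1}$, are at most $t^{-20}$.
\end{lemma}

\begin{proof}
Write $n=n(t)$. At any point $z$, the chain rule, (H1) and \eqref{disp} give
\begin{equation}\label{d2}
\|D^2(g_j\circ\dots\circ g_{j'})(z)\|\le C\sum_{t_0\le s<t,\ z\in\Omega_s}\rho_s(z)^{-1}.
\end{equation}
For $z\in\Omega_t$ this is at most $Ce^{-cN_n}/\rho_t(z)$, by \eqref{sparse} and Lemma \ref{sep}.

Let $\eta_t$ and $\eta'_t$ be the suprema of $\rho_t|\ddot x^\pm|$ and $|\dot x^+-\dot x^-|$ over the marked strips. They vanish for $t=t_0$. The sides are pulled back by $f_{t-1}$, whose derivative is close to $A$. So
$$\eta_t\le\tfrac12\eta_{t-1}+Ce^{-cN_n},\qquad\eta'_t\le\tfrac12\eta'_{t-1}+C\eta_{t-1}+Ce^{-cN_n},$$
and both decay faster than any power of $t$.

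Let $z\in\Omega_t$ and $z'=f_{t-1}^{-i}z$, with $0\le i\le n^2$. Suppose $z'\in\Omega_s$ with $t_0\le s<t$. If $s\le t/2$, then $\rho_s(z')\ge e^{ct}\rho_t(z)$ by \eqref{width}. Otherwise $z\in\Omega_{s-i}$, and
$$\rho_s(z')\ge3^{-i}\rho_{s-i}(z)\ge c\,3^{-n^2}e^{cN_n}\rho_t(z).$$
Applying \eqref{d2} at the points $z'$ gives $\rho_t|\nabla e_t|\le C^{n^2}e^{-cN_n}$. Finally, $z'\notin\Omega_{t-1}$ by \eqref{sparse}. So $f_{t-1}=f_{t-2}$ near these points, and contraction of cones bounds the last angle by $C2^{-(n-1)^2}$.
\end{proof}

For $p$ on a marked center line, let $\mathbf s$ be the tangent vector of the center line with $y$-component $1$. Let $\mathbf e\in e_t(p)$ satisfy $\det(\mathbf e,\mathbf s)=1$. Define
$$L_p(u,v)=p+\rho_t(p)(u\mathbf e+v\mathbf s),\qquad\langle\psi,\Psi\rangle_p=\iint\psi(L_p(u,v))\Psi(u,v)\,du\,dv .$$
Put $\sigma_t(p)=(\rho_{t-1}(\pi p)/\rho_t(p))^2\in[1,8]$, and let $\partial=\rho_t\,d/dy$ along center lines.

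Lemma \ref{flat} says that, on bounded sets in the chart $L_p$ and up to errors $O(t^{-20})$, the strip is $\{|u|<1/2\}$ and $f_{t-1}$ is affine. The map $f_{t-1}$ respects the sides, the direction $\mathbf e$ and the area. This gives the following facts inside marked strips.
\begin{itemize}
\item[(F1)] $d(u_{t-1}\circ f_{t-1})=du_t+O(t^{-20}/\rho_t)$, and so $u_{t-1}\circ f_{t-1}=u_t+O(t^{-20})$.
\item[(F2)] On bounded sets, $u_t\circ L_p=u+O(t^{-20})$ in $C^1$, and
$$L_{\pi p}^{-1}\circ f_{t-1}\circ L_p(u,v)=(u,v/\sigma_t(p))+O(t^{-20}).$$
\item[(F3)] The Jacobian of $\pi$ with respect to $\mu_t$ and $\mu_{t-1}$ is $1+O(t^{-20})$.
\item[(F4)] $\partial\log\rho_t$ and $\partial\sigma_t$ are $O(t^{-20})$. For $|\psi|\le1$ and a fixed smooth compactly supported $\Psi$,
$$\partial\langle\psi,\Psi\rangle_p=-\langle\psi,\partial_v\Psi\rangle_p+O(t^{-20}).$$
\end{itemize}

We now define $g_t$. Fix a smooth even probability density $h$ supported in $[-1/4,1/4]$. For $\sigma\in[1,8]$ put
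$$k_\sigma(v)=\frac1\sigma h\Big(\frac v\sigma\Big),\qquad l_\sigma(v)=\int_{-\infty}^v\frac s\sigma k_\sigma(s)\,ds .$$
These functions are supported in $[-2,2]$, and $\partial_\sigma k_\sigma=-l_\sigma''$. We write $\int d\kappa$ for integration over the two families $\kappa=k_\sigma$ and $\kappa=l_\sigma$, with the measure $d\sigma$ on each. Define a quantity $b_t\ge0$ and divergence-free fields $X_{p,\kappa}$ by
$$b_t(p)^2=\int\langle\phi,h\otimes\kappa'\rangle_p^2\,d\kappa,\qquad X_{p,\kappa}=(L_p)_*\big(h(u)\kappa'(v),-h'(u)\kappa(v)\big).$$

Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. With $n=n(t)$, put
$$Y_t(p)=\sum_{n^2\le i\le t-2^n}\alpha_{t-i}(\pi^ip),\qquad\theta_t=\chi\Big(\frac{Y_t}{B_n}\Big),\qquad\theta'_t=\chi\Big(\max_{2^n\le s<t}\frac{\|Z_s\|}{\delta_n}\Big).$$
Empty sums and maxima are zero. Let $\theta''_t(p)=1-\chi(t^{20}d)$, where $d$ is the vertical distance from $p$ to the top and bottom of its strip. Put $\chi_t=\theta_t\theta'_t\theta''_t$. Then $g_t$ is the time-one map of
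\begin{equation}\label{field}
X_t=\gamma_t\iint\chi_t(p)\,\langle\phi,h\otimes\kappa'\rangle_p\,X_{p,\kappa}\,d\kappa\,\frac{d\mu_t(p)}{\rho_t(p)^2},
\end{equation}
where $p$ ranges over the marked center lines. This field is smooth, divergence-free and compactly supported in $\Omega_t$. Finally, integrating over the center line of $p$, set
$$\alpha_t(p)=\gamma_t\int\chi_t(q)b_t(q)\,\chi\Big(\frac{|y(q)-y(p)|}{100\rho_t(q)}\Big)\frac{dy(q)}{\rho_t(q)} .$$

Property (H1) follows directly from \eqref{field}. Since $\pi$ contracts heights and $\rho_{t-i}(\pi^ip)\ge2^i\rho_t(p)$, we have
\begin{equation}\label{slow}
|\partial Y_t|\le C4^{-n^2}\le t^{-20}.
\end{equation}
If $Y_t(p)\ge\frac34B_n$, then $\alpha_t(p)=0$ by \eqref{slow}, and (H2) follows from the previous generation. Otherwise the sum in (H2) is at most $\frac34B_n+Cn^2\gamma_t\le B_n$. Off the support of $X_t$ we have $Z_t=Z_{t-1}$, where $Z_{t-1}$ is read as $0$ if $t=2^n$. On the support, Lemma \ref{flat} and the definition of $\theta'_t$ give $\|Z_t\|\le\delta_n/2+C\gamma_t\le\delta_n$. This proves (H3) and completes the induction.

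By Lemma \ref{flat}, $\|Df_j\circ g_s-Df_j\|_\infty\le Cs^{-20}$ for $j<s$. With (H3), this gives
$$\|Df_t-Df_{2^n-1}\|_\infty\le C\delta_n\qquad(t\ge2^n).$$
Hence $f_t$ converges in $C^1$, uniformly in $\phi$, to an area-preserving diffeomorphism $f[\phi]$. By \eqref{d2} and \eqref{width}, $\omega_{f[\phi]}(r)\le C\delta_n+Ce^{2^n}r$ for every $n$. Thus $f[\phi]$ lies in the $C^1$-compact set
$$\mathcal F=\{f\text{ area-preserving}:\ d_{C^1}(f,A)\le C\delta_{n_0},\ \ \omega_f(r)\le C|\log r|^{-\beta}\text{ for }r<\tfrac12\}.$$
Each $g_t$ depends continuously on $\phi\in L^2$, so $\phi\mapsto f[\phi]$ is continuous. For large $n_0$, the set $\mathcal F$ consists of Anosov diffeomorphisms and lies in the given neighborhood of $A$.

We record one more estimate. Let $o_t(z)=(\osc_\phi+\osc_{\phi^2})(z,100\rho_t(z))$ on $\Omega_t$, and $o_t=0$ elsewhere. For $z$ in the horizontal section of $p$,
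\begin{equation}\label{sq}
b_t(p)\le Co_t(z),\qquad\alpha_t(p)\le C\gamma_to_t(z),\qquad\Big\|\sum_{t\ge t_0}o_t^2\Big\|_2\le C .
\end{equation}
The last inequality follows from Theorem \ref{wilson} with $q=4$, since the marked widths at each point decrease geometrically.

\subsection{The fixed point}
Let $T$ be a large even integer. For $f\in\mathcal F$ and a disk $U$ centered at $0$, put
$$H(z)=\inf\{j\ge0:f^{-j}z\in U\},\qquad\phi=e^{-H/T}.$$
The function $\phi\in L^2$ depends continuously on $f$ and on the radius of $U$. Its integral increases strictly with the radius, from $0$ to more than $1/2$ at radius $1/2$. Choose the unique radius for which $\int\phi\,dm=1/2$, and call the resulting function $\Phi_T(f)$. The map $\Phi_T$ is continuous on $\mathcal F$.

So $\phi\mapsto\Phi_T(f[\phi])$ is a continuous self-map of the closed convex set $\{0\le\phi\le1\}\subset L^2$, with precompact image. By Schauder's theorem it has a fixed point $\phi_T$. Until the end of the section we write $\phi=\phi_T$ and $f=f[\phi_T]$. Then
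\begin{equation}\label{eqphi}
\phi=1\text{ on }U,\qquad\phi=e^{-1/T}\phi\circ f^{-1}\text{ off }U,\qquad\|\phi\circ f^{-1}-\phi\|_1\le1/T .
\end{equation}
The last inequality holds because $\phi-e^{-1/T}\phi\circ f^{-1}$ is nonnegative and has integral at most $1/(2T)$.

Let $P_r$ be convolution with a standard mollifier at scale $r$, and put
$$\mathcal E(j)=\|\phi-P_{e^{-j}}\phi\|_2^2 .$$
Our goal is a bound for $\mathcal E(j)$ that is uniform in $T$. The function $\phi1_{\{H<j/2\}}$ is locally constant off curves of total length at most $C3^{j/2}$. Therefore $\mathcal E(j)\le C(e^{-j/T}+e^{-j/3})$, and
\begin{equation}\label{base}
\mathcal E(j)\le C/j\qquad\text{for }j\ge T\log^2T .
\end{equation}

\subsection{Estimates for the fixed point}
Let $K\ge16$ and $\tau\le T\log^2T$ be powers of two, with $\tau$ large in terms of $K$ and $t_0$. Put $n'=n(4K\tau)$ and $N=N_{n'}$. For $\tau/2\le t\le4K\tau$, let $\Omega'_t\subset\Omega_t$ be the union of the strips with $t\in M_{n'}$, and let $\mu'_t$ be the restriction of $\mu_t$ to their center lines. Up to null sets,
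$$f^{-1}\Omega'_{t-1}=\Omega'_t,\qquad\Omega'_s\cap\Omega'_t=\emptyset\quad\text{if }0<t-s\le N .$$
We write $a\lesssim b$ if $a\le C_K(\log\tau)^Cb$, with $C_K$ independent of $\tau$ and $T$. For example, the total masses of the measures $\mu'_t$ have sum $\lesssim\tau^{1-4\eps}$.

\begin{lemma}\label{azuma}
Let $\psi$ be a Lipschitz function on $[-\frac12,\frac12]$ with integral zero, let $|a_t|\le1$, and put $W=\sum_{t=\tau/2}^{4K\tau}a_t1_{\Omega'_t}\psi(u_t)$. Then
$$m\{|W|>s\,\tau^{1/2-2\eps}\}\le Ce^{-cs^2}\qquad(s>0),$$
where $C$ and $c$ may depend on $K$ and $\psi$.
\end{lemma}

\begin{proof}
On a horizontal section of a rectangle $R_i$, let $\mathcal B_t$ be the filtration by strips of generation $t$. The $t$-th term of $W$ has conditional mean zero given $\mathcal B_t$. By Lemma \ref{sep}, it is within $Ce^{-N/2}$ of its conditional expectation given $\mathcal B_{t+N}$. The successive $t$ with $z\in\Omega'_t$ are stopping times more than $N$ apart. So, up to an error $o(1)$, $W$ is a sum of at most $4K\tau/N$ bounded martingale differences. Apply Azuma's inequality.
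\end{proof}

\begin{lemma}\label{gain}
$\displaystyle\sum_{t=\tau}^{2K\tau}\int\chi_tb_t^2\,d\mu'_t\lesssim\tau^{-5\eps}$.
\end{lemma}

\begin{proof}
Put $w_t=1_{\Omega'_t}u_t$. By \eqref{disp} and Lemma \ref{sep}, the maps $g_{t+1},g_{t+2},\dots$ together move points of $\Omega_t$ by $O(t^{-20}\rho_t)$. So (F1), Taylor's formula and \eqref{sq} give
$$w_{t-1}\circ f=w_t\circ g_t+O(t^{-20})=w_t+1_{\Omega'_t}X_t\cdot\nabla u_t+O(\gamma_t^2o_t^2+t^{-20}).$$
By (F2),
$$\int\phi\,X_{p,\kappa}\cdot\nabla u_t\,dm=\rho_t(p)^2\big(\langle\phi,h\otimes\kappa'\rangle_p+O(t^{-20})\big).$$
Substituting \eqref{field}, we obtain
\begin{equation}\label{key}
\int\phi\,(w_{t-1}\circ f-w_t)\,dm=\gamma_t\int\chi_tb_t^2\,d\mu'_t+O\Big(\gamma_t^2\int o_t^2\,dm+t^{-20}\Big).
\end{equation}

Let $\zeta_t$ equal $1$ on $[\tau,2K\tau]$, vanish outside $(\tau/2,4K\tau)$, and be affine in between. Put $a_t=\zeta_t/\gamma_t$. Then $|a_t|\lesssim\tau^{1/2-3\eps}$ and $|a_{t+1}-a_t|\lesssim\tau^{-1/2-3\eps}$. Multiply \eqref{key} by $a_t$ and sum over $t$. By \eqref{sq}, the errors add up to $\lesssim\gamma_\tau\le\tau^{-5\eps}$. The left sides add up to
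$$\int\phi\sum_t(a_{t+1}-a_t)w_t\,dm+\int(\phi\circ f^{-1}-\phi)\sum_ta_{t+1}w_t\,dm .$$
By Lemma \ref{azuma}, the first integral is $\lesssim\tau^{-1/2-3\eps}\tau^{1/2-2\eps}=\tau^{-5\eps}$. For the second, use \eqref{eqphi} and split at $s=\log T$ in Lemma \ref{azuma}. This bounds it by $\lesssim\tau^{1-5\eps}T^{-1}\log T$, which is $\lesssim\tau^{-5\eps}$ because $\tau\le T\log^2T$.
\end{proof}

Next we show that the cut-offs have little effect.

\begin{lemma}\label{cut}
Put $\Theta_t=\int(1-\theta_t)\,d\mu'_t$. Then
$$\max_{\tau\le t<2K\tau}\Theta_t\lesssim\tau^{-5\eps},\qquad\sum_{\tau\le t<2K\tau}\int\theta_tb_t^2\,d\mu'_t\lesssim\tau^{-5\eps}.$$
\end{lemma}

\begin{proof}
Let $n=n(t)$. By (F3), the Cauchy--Schwarz inequality and Lemma \ref{gain},
$$\Theta_t\le\frac4{B_n}\int Y_t\,d\mu'_t\le\frac{C\gamma_\tau}{B_n}\sum_{s=2^n}^t\int\chi_sb_s\,d\mu'_s\lesssim\tau^{-1/2-\eps}\big(\tau^{1-4\eps}\tau^{-5\eps}\big)^{1/2}\le\tau^{-5\eps}.$$

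For the second estimate we must remove $\theta'_t$ and $\theta''_t$ from Lemma \ref{gain}. The set $\{\theta''_t<1\}$ has measure $O(t^{-20})$. To treat $\theta'_t$, fix a level $n$. Let $Z$ be the last matrix $Z_s$ of this level, and let $Z^*$ be the maximum of $\|Z_s\|$ over the level. We have
$$Z_s=Z_{s-1}\circ g_s+(I+Z_{s-1}\circ g_s)D(g_s-\mathrm{id}).$$
Take the squared Hilbert--Schmidt norm and integrate. After integration by parts, the cross term is $O(s^{-20})$, by Lemma \ref{flat}. Hence \eqref{sq} gives
$$\|Z\|_2^2\le C\sum_s\Big(\gamma_s^2\int o_s^2\,dm+s^{-20}\Big)\le C\gamma_\tau^2 .$$

The value $Z_s(z)$ can differ from $Z_{s-1}(z)$ only if $z$ is in the support of $X_s$. In that case the disk $B(z,s^{-10}\rho_s(z))$ lies in $\Omega_s$. On this disk $Z_s$ varies by $O(s^{-10})$, and the later maps move points by $O(s^{-20}\rho_s)$. By the divergence theorem, the average of $Z$ over the disk is $Z_s(z)+O(s^{-10})$. The Hardy--Littlewood maximal inequality now gives $\|Z^*\|_2\le C\gamma_\tau$.

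If $\theta'_t(p)<1$, then $Z^*>\delta_n/8$ on the whole horizontal section of $p$. Thus, by \eqref{sq},
$$\sum_{n(t)=n}\int(1-\theta'_t)b_t^2\,d\mu'_t\le\frac C{\delta_n}\int Z^*\sum_to_t^2\,dm\le\frac{C\gamma_\tau}{\delta_n}\lesssim\tau^{-17\eps}.$$
The number of levels involved depends only on $K$, so the lemma follows.
\end{proof}

Define the local variances
$$\var_\sigma(p)=\langle\phi^2,h\otimes k_\sigma\rangle_p-\langle\phi,h\otimes k_\sigma\rangle_p^2,\qquad V_t=\int\var_1\,d\mu'_t .$$

\begin{lemma}\label{mono}
For $\tau\le s<t<2K\tau$ we have $V_s-V_t\lesssim\tau^{-5\eps}$.
\end{lemma}

\begin{proof}
We compare consecutive generations. Discard the points $p$ with $\theta''_t(p)<1$, and those for which $\pi p$ is within $C\rho_t(p)$ of $\partial U$. They have $\mu'_t$-measure $O(t^{-20})$. For any other $p$, let
$$\Psi=\rho_t(p)^{-2}(h\otimes k_{\sigma_t(p)})\circ L_p^{-1},\qquad g=f_{t-1}^{-1}\circ f .$$
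By (F2), $\var_1(\pi p)$ is, up to $O(t^{-20})$, the variance of $\phi\circ f_{t-1}$ for the probability $\Psi\,dm$. By \eqref{eqphi}, on the support of $\Psi$ this function is either constant or equal to $e^{-1/T}\phi\circ g^{-1}$. So its variance is at most the variance of $\phi$ for $(\Psi\circ g)\,dm$.

Now $\|\Psi\circ g-\Psi\circ g_t\|_1=O(t^{-20})$. The function $\Psi\circ g_t-\Psi$ has integral zero and Lipschitz constant at most $C\alpha_t(p)\rho_t(p)^{-3}$. Hence, for $z$ in the horizontal section of $p$,
\begin{equation}\label{v1}
\var_1(\pi p)\le\var_{\sigma_t(p)}(p)+C\gamma_to_t(z)^2+Ct^{-20}.
\end{equation}

Next, $\partial_\sigma k_\sigma=-l''_\sigma$ and (F4) give
\begin{align*}
\partial_\sigma\var_\sigma={}&\partial\Big(\langle\phi^2,h\otimes l'_\sigma\rangle-2\langle\phi,h\otimes k_\sigma\rangle\langle\phi,h\otimes l'_\sigma\rangle\Big)\\
&-2\langle\phi,h\otimes k'_\sigma\rangle\langle\phi,h\otimes l'_\sigma\rangle+O(t^{-20}).
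\end{align*}
Integrate over $1\le\sigma\le\sigma_t(p)$, and then against $\theta_t\,d\mu'_t$. After integration by parts, the first term contributes $O(t^{-20})$, by (F4) and \eqref{slow}; the boundary terms add up to $O(\max\rho_t)$. Therefore
\begin{equation}\label{v2}
\int\theta_t(\var_{\sigma_t}-\var_1)\,d\mu'_t\le\int\theta_tb_t^2\,d\mu'_t+Ct^{-20}.
\end{equation}

Put
$$\widehat V_t=\int\theta_t\var_1d\mu'_t+\Theta_t,\qquad r_t=\int\theta_tb_t^2\,d\mu'_t+C\gamma_t\int o_t^2\,dm+Ct^{-20}.$$
Since $0\le\var_1\le1$, we have $V_t\le\widehat V_t\le V_t+\Theta_t$. If $t-1$ and $t$ have the same level, then $\theta_t\le\theta_{t-1}\circ\pi$. In this case (F3), \eqref{v1} and \eqref{v2} give $\widehat V_{t-1}\le\widehat V_t+r_t$. If $t$ begins a level, then $\theta_t=1$, and they give $V_{t-1}\le V_t+r_t$. Sum these inequalities and use Lemma \ref{cut} and \eqref{sq}.
\end{proof}

\subsection{Conclusion}
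By (F2) and Fubini's theorem, for $|\psi|\le1$,
$$\int\langle\psi,h\otimes k_1\rangle_p\,d\mu'_t(p)=\int_{\Omega'_t}\psi\,h(u_t)\,dm+O(t^{-20}).$$

For $\tau\le t<2\tau$, the scale $r=e^{-4\tau}$ is exponentially smaller than $\rho_t$. So Jensen's inequality gives $\langle(\phi-P_r\phi)^2,h\otimes k_1\rangle_p\le4\var_1(p)+O(t^{-20})$. By Lemma \ref{markers}(3), and Lemma \ref{azuma} applied to $h-1$,
$$\sum_{\tau\le t<2\tau}1_{\Omega'_t}h(u_t)\ge\frac{c\tau}N$$
outside a set of measure $O(N/\tau)$. Here $c$ does not depend on $K$. It follows that
$$\mathcal E(4\tau)\le\frac{CN}\tau\sum_{\tau\le t<2\tau}V_t+O(N/\tau).$$

For $K\tau\le t<2K\tau$, the scale $r'=e^{-K\tau/2}$ is exponentially larger than $\rho_t$. So $\var_1(p)\le\langle(\phi-P_{r'}\phi)^2,h\otimes k_1\rangle_p+O(t^{-20})$. Each point lies in at most $2K\tau/N$ of these sets $\Omega'_t$. Hence
$$\frac N{K\tau}\sum_{K\tau\le t<2K\tau}V_t\le C\mathcal E(K\tau/2)+O(N/\tau).$$

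Lemma \ref{mono} compares the two averages, and $N\lesssim\tau^{4\eps}$. We obtain
\begin{equation}\label{rec}
\mathcal E(4\tau)\le C_1\mathcal E(K\tau/2)+C_K\tau^{-\eps/2},
\end{equation}
where $C_1$ is independent of $K$. Fix $K$ with $C_1(K/8)^{-\eps/2}\le1/2$. Downward induction, starting from \eqref{base} and using \eqref{rec}, gives
$$\mathcal E(j)\le C'j^{-\eps/2}$$
for all powers of two $j$, with $C'$ independent of $T$. Thus the family $\{\phi_T\}$ is precompact in $L^2$.

Along a sequence $T\to\infty$, we have $\phi_T\to\phi_\infty$ in $L^2$ and $f[\phi_T]\to f_\infty\in\mathcal F$. By \eqref{eqphi}, $\phi_\infty\circ f_\infty=\phi_\infty$ almost everywhere. Suppose that $\phi_\infty$ is constant. Then it equals $1/2$, so $H/T\to\log2$ in measure, and $m\{T/2\le H<T\}\to1$. On the other hand $f^{-1}\{H=j+1\}\subset\{H=j\}$, which implies
$$m\{H<T/2\}\ge m\{T/2\le H<T\}.$$
This is a contradiction. So $f_\infty$ is not ergodic, and (i) is proved.\qed

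\section{The proof of Theorem \ref{main} (ii)}

We push a smooth foliation forward until its leaves are nearly unstable, and estimate the relative entropy of the conditional measures of area on these leaves. Each iterate changes this entropy only by a term that is quadratic in the modulus of continuity. Lemma \ref{const} then applies to every invariant set. In this section, constants depend only on $f$.

\subsection{Boxes}
Replacing $f$ by an iterate preserves Assumption \ref{sqdini} and all invariant sets. So we may suppose that $Df$ preserves a narrow cone field around $E^u$, expands its vectors by at least $2$, and contracts angles in it by at least $2$. We suppose the same for $Df^{-1}$ and $E^s$. Let $\Lambda$ be a Lipschitz constant for $f^{\pm1}$, and put
$$\bar\omega(r)=\sum_{j\ge0}2^{-j}\big(\omega_f(\Lambda^jr)+\min(1,\Lambda^jr)\big).$$
Then $\bar\omega(\Lambda r)\le2\bar\omega(r)$, and $\int_0^1\bar\omega(r)^2dr/r<\infty$ by Minkowski's inequality. Let $\mathcal W$ be a smooth foliation tangent to the unstable cone field. By the contraction of angles, the tangent fields of the foliations $f^n\mathcal W$, $n\ge0$, all have modulus of continuity $C\bar\omega$. So does $E^s$. Let $\nu$ be the unit covector annihilating $E^s$, oriented locally, and write $f^*\nu=J\nu$ with $J>0$.

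Fix a disk $B$ of small radius $r$, and an integer $n$. Put $\eps_j=\bar\omega(2^{-j}r)$. For $0\le j\le n$, a \emph{$j$-box} is a quadrilateral of diameter $O(2^{-j}r)$, bounded by two stable arcs and two arcs of $f^{n-j}\mathcal W$, whose side lengths agree within a factor $3$. It is foliated by arcs of $f^{n-j}\mathcal W$ joining its stable sides. A $j$-box of diameter $d$ is within distance $O(\eps_jd)$ of a nondegenerate parallelogram, and its arcs are parallel up to an angle $O(\eps_j)$.

Choose a $0$-box $R\supset B$. The preimage of a $j$-box can be cut along arcs into boundedly many $(j+1)$-boxes. In this way we divide each $f^{-j}R$, $j\le n$, into $j$-boxes.

Disintegrate $m$ on $f^{-j}R$ along the arcs. For $j=n$ the foliation is smooth, so the conditional probabilities have densities $1+O(2^{-n}r)$ with respect to normalized length. Since $f$ preserves area, for every $j$ they have the form $\varrho_j\nu$, where
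$$\varrho_{j+1}=J\cdot\varrho_j\circ f .$$
For $z$ in a $j$-box $Q$, let $p(z),q(z)$ be the endpoints of its arc, and let $\nu_Q$ be the average of $\nu$ over $Q$. Put
$$\ell_j=\nu_Q(q-p),\qquad\Delta_j=\int_{f^{-j}R}\log(\varrho_j\ell_j)\,dm .$$

\begin{lemma}\label{second}
$|\Delta_j-\Delta_{j+1}|\le C\eps_j^2\,m(R)$.
\end{lemma}

\begin{proof}
Write $\eta=\eps_j$. Let $Q$ be a $j$-box, and let $Q'\subset f^{-1}Q$ be one of the $(j+1)$-boxes, of diameter $d$. Put $G=\nu_Q\circ f$, using affine coordinates near $Q$. The contribution of $Q'$ to $\Delta_j-\Delta_{j+1}$ is
$$\int_{Q'}\Big(\log\frac{G(q)-G(p)}{\nu_{Q'}(q-p)}-\log J\Big)dm .$$
Let $e$ be a unit vector tangent to one of the arcs of $Q'$. We claim that
\begin{equation}\label{claim}
\avg_{Q'}\log\frac{G(q)-G(p)}{\nu_{Q'}(q-p)}=\avg_{Q'}\log\frac{dG(e)}{\nu_{Q'}(e)}+O(\eta^2).
\end{equation}

Write $G=G_0+G_1$, where $G_0$ is linear and $\avg_{Q'}dG_1=0$. On a disk of radius $Cd$ containing $Q'$, we have $|dG_1|=O(\eta)$. So the right side of \eqref{claim} is $\log(G_0(e)/\nu_{Q'}(e))+O(\eta^2)$. The covector $G_0$ is within $O(\eta)$ of a multiple of $\nu_{Q'}$, and $q-p$ makes an angle $O(\eta)$ with $e$. Hence
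$$\log\frac{G(q)-G(p)}{\nu_{Q'}(q-p)}=\log\frac{G_0(e)}{\nu_{Q'}(e)}+\frac{G_1(q)-G_1(p)}{G_0(q-p)}+O(\eta^2).$$
The middle term on the right is $O(\eta)$. To compute its average, replace $Q'$ by an approximating parallelogram $P$ with one side parallel to $e$, and replace the arcs by the segments parallel to $e$. This changes the domain by a relative area $O(\eta)$ and moves $p,q$ by $O(\eta d)$. So it changes the average by $O(\eta^2)$. By Fubini's theorem, the new average is $\avg_PdG_1(e)/G_0(e)$. This is $O(\eta^2)$, because $\avg_{Q'}dG_1=0$. The claim follows.

Since $\nu_{fz}(Df(z)e)=J(z)\nu_z(e)$, we have
$$\log\frac{dG(e)}{\nu_{Q'}(e)}-\log J=\log\frac{\nu_z(e)}{\nu_{Q'}(e)}-\log\frac{\nu_{fz}(Df(z)e)}{\nu_Q(Df(z)e)} .$$
By the definition of $\nu_{Q'}$, the first term on the right has average $O(\eta^2)$ over $Q'$. In the second term, replace $Df(z)e$ by a fixed vector tangent to an arc of $Q$. The error is $O(\eta^2)$, since the two directions and the two covectors each differ by $O(\eta)$. The resulting expression no longer depends on $Q'$. Its average over $f^{-1}Q$ is $O(\eta^2)$, by the definition of $\nu_Q$ and the invariance of area. Summing over $Q'$ and $Q$ proves the lemma.
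\end{proof}

\subsection{Conclusion}
For an arc $\Gamma$ of $R$, let $m_\Gamma$ be the conditional probability of $m$, and let $\nu_\Gamma$ be the probability on $\Gamma$ proportional to $\nu$. We have $\Delta_n=O(\eps_n)m(R)$ and $\ell_0=(1+O(\eps_0))\int_\Gamma\nu$. By Lemma \ref{second}, the mean over $R$ of the relative entropy of $m_\Gamma$ with respect to $\nu_\Gamma$ is at most
$$\eta_0(r):=C\Big(\eps_0+\sum_{j\ge0}\eps_j^2\Big).$$
This bound is independent of $n$ and of the center of $B$. It tends to $0$ with $r$, by Assumption \ref{sqdini}. By Pinsker's inequality, the mean of $\|m_\Gamma-\nu_\Gamma\|$ is at most $\sqrt{2\eta_0(r)}$.

Let $E$ be an invariant set, and let $\phi_n$ be the function equal to $m_\Gamma(E)$ on each arc $\Gamma$ of $R$. By invariance, $\int_R|1_E-\phi_n|\,dm$ equals the corresponding integral for the arcs of $f^{-n}R$, whose lengths tend to zero. Approximating $1_E$ in $L^1(\T)$ by continuous functions, we see that it tends to zero as $n\to\infty$.

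Let $\psi$ be a $C^1$ function supported in $B$, and let $\xi$ be the tangent field of the arcs with $\nu(\xi)=1$. On each arc, $\int\phi_n\,d\psi(\xi)\,d\nu_\Gamma=0$. For large $n$, the field $\xi$ is within $O(\eps_0)$ of a constant vector $e^u$ spanning $E^u$ at the center of $B$. Integrating over the arcs and letting $n\to\infty$, we get
$$\Big|\int_Ed\psi(e^u)\,dm\Big|\le C\sqrt{\eta_0(r)}\,r^2\|\nabla\psi\|_\infty .$$
The same argument for $f^{-1}$ gives such an inequality for the stable direction. The two directions are uniformly transverse, so Lemma \ref{const} applies and $m(E)\in\{0,1\}$. This proves (ii).\qed

\end{document}
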